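\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\sphere}{\widehat{\mathbb C}}
\newcommand{\bbd}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wh}{\widehat}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Standing Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{Conical Points and Persistently Recurrent Critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of the Julia set of a rational map is \emph{conical} if, at
infinitely many moments, a disk of fixed radius pulls back along its
orbit with bounded degree. By a theorem of Ma\~n\'e, the orbit of a
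non-conical point converges to the union of the parabolic cycles and
the limit sets of the recurrent critical points. We prove that the
recurrent critical points which are themselves conical may be
discarded from this statement, provided that those sharing a limit
set are conical at common moments. These moments may be arbitrarily
sparse, and no puzzle or assumption on the topology of the Julia set
is used.

In particular, suppose that the Julia set contains a single recurrent
critical point and that this point is conical; a positive upper
Lyapunov exponent at its image is enough. Then every point of the
Julia set is conical or lands on a parabolic cycle. The map has no
Cremer points or rotation domains, and either its Julia set has zero
area or the map is ergodic on the whole sphere.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A rational map fails to expand its Julia set only because of its
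critical orbits. Lyubich \cite{L1} gave this principle a
measure-theoretic form: unless the Julia set is the whole sphere,
almost every orbit in it converges to the postcritical set. Ma\~n\'e
\cite{Ma} showed that, parabolic cycles apart, only the
\emph{recurrent} critical points obstruct expansion. His theorem is
the basis of the theory of non-recurrent maps \cite{CJY}, \cite{U},
and Blokh, Mayer and Oversteegen \cite{BMO} obtained the
corresponding refinement of Lyubich's result.

For polynomials with a Branner--Hubbard or Yoccoz puzzle, one goes
further and distinguishes two kinds of recurrence (see \cite{BH},
\cite{L2}, \cite{KS}). Arbitrarily small neighborhoods of a
\emph{reluctantly} recurrent critical point grow to a definite size
with bounded degree, and such a point does little harm. The real
difficulties come from \emph{persistently} recurrent points. The
proofs of this rely on the nesting of puzzle pieces, and a general
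rational map is not known to have a puzzle. To our knowledge, it has
remained open whether reluctant recurrence is harmless for rational
maps, even when the Julia set contains only one critical point. In
this paper we show that it is.

Throughout, $f$ is a rational map of degree $d\ge2$ with Julia set
$J$. Distances, disks $B(z,r)$, derivatives and areas are spherical.
A \emph{pull-back of depth $n$} of a domain $V$ is a component $W$ of
$f^{-n}(V)$, and $\deg W$ is the degree of $f^n:W\to V$. The
pull-back of $B(f^n(x),r)$ of depth $n$ that contains $x$ is denoted
by $U(x,n,r)$. By a \emph{recurrent critical point} we always mean a
critical point $c\in J$ with $c\in\omega(c)$.

\begin{dfn}[Conical]
A point $x\in J$ is \emph{conical} if there are $r>0$ and $D\ge1$
such that $\deg U(x,n,r)\le D$ for infinitely many $n$. A finite
subset of $J$ is \emph{conical} if the same $r$, $D$ and infinite set
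of moments $n$ serve for all of its points.
\end{dfn}

For a single point, this is the bounded-degree notion used in
\cite{H} and \cite{Mk}. The result that we sharpen is the following.

\begin{thm}[Ma\~n\'e \cite{Ma}]\label{mane}
Suppose that $y\in J$ is not a parabolic periodic point and is not in
the $\omega$-limit set of a recurrent critical point. Then $y$ has a
neighborhood whose pull-backs have bounded degree and have diameters
tending to zero with the depth. Hence every $x\in J$ with
$y\in\omega(x)$ is conical.
\end{thm}

Expansion in the presence of recurrent critical points has been
obtained without puzzles under the Collet--Eckmann condition
\cite{PR}, under summability conditions \cite{GS}, and under backward
contraction \cite{RL}. These hypotheses constrain the critical orbits
at all large times or at all small scales. Being conical is a
condition along a single sequence of times, and it says nothing about
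the times in between.

\begin{dfn}[Reluctant and Persistent]\label{defrel}
Divide the recurrent critical points into \emph{classes}, two points
being in the same class if their $\omega$-limit sets coincide. A
recurrent critical point is \emph{reluctant} if its class is a
conical set, and \emph{persistent} otherwise. Let $\Pi$ be the union
of the parabolic cycles and of the sets $\omega(c)$ with $c$
persistent.
\end{dfn}

The set $\Pi\subset J$ is closed and forward invariant. Our main
result combines Theorems~\ref{stability}, \ref{shrinking} and
\ref{conical}.

\begin{thm}\label{MT1}
Let $f$ be a rational map of degree at least two.
\begin{enumerate}
\item For every $y\in J\setminus\Pi$ and $\e>0$ there is a disk about
$y$ all of whose pull-backs have diameter at most $\e$. For a small
enough disk, these diameters tend uniformly to zero with the depth.
\item Every $x\in J$ with $\omega(x)\not\subset\Pi$ is conical.
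\end{enumerate}
\end{thm}

In contrast with Theorem~\ref{mane}, the pull-backs in (1) need not
have bounded degree, and the orbit of a reluctant point is allowed to
be dense in $J$. When every class is a single point, the theorem
identifies exactly where the non-conical orbits go.

\begin{thm}\label{MT2}
Suppose that distinct recurrent critical points have distinct
$\omega$-limit sets, as is the case if there is only one. Then $\Pi$
is the union of the $\omega$-limit sets of all non-conical points of
$J$. Moreover, the following are equivalent.
\begin{enumerate}
\item Every recurrent critical point is conical.
\item Every point of $J$ is conical or lands on a parabolic cycle.
\end{enumerate}
\end{thm}

\begin{rem}
For a class with several points, our proof does use the common
moments in Definition~\ref{defrel}. We do not know whether it is
enough that each point of the class be conical. Persistent recurrence
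is also sometimes defined through backward orbits in the postcritical
set \cite{LM}, \cite{Mk}. We do not claim that the two definitions
agree for all rational maps.
\end{rem}

Let us describe the proof. Near each reluctant point $c$ we find a
point $z_c$ whose later orbit avoids a neighborhood of $c$ much
larger than $\dist(z_c,c)$. We put these orbits into a closed forward
invariant set $F$, and we measure each pull-back against its distance
to $F$. A pull-back that captures $c$ then becomes so small, relative
to $F$, that its previous history, and with it the accumulated
degree, can be forgotten. The covering argument in our induction goes
back to Ma\~n\'e \cite{Ma}, and measuring pull-backs in the
complement of a forward invariant set is an idea of Shishikura and
Tan \cite{ST}. The new ingredients are the points $z_c$ and the
restart which they make possible.

\subsection{Applications: Neutral Dynamics and Typical
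Orbits}\label{applic}

The corollaries below are proved in Section~\ref{secapp}. With
``recurrent'' in place of ``persistent'', the first of them is due to
Ma\~n\'e \cite{Ma}.

\begin{cor}\label{neutral}
All Cremer points, and the boundaries of all Siegel disks and Herman
rings, lie in the union of the $\omega$-limit sets of the persistent
critical points.
\end{cor}

The second refines the theorems of \cite{L1} and \cite{BMO} in the
same way.

\begin{cor}\label{typical}
At least one of the following holds.
\begin{enumerate}
\item $J=\sphere$, the map $f$ is ergodic with respect to area, and
almost every point is conical and has a dense orbit.
\item For almost every $x\in J$, the set $\omega(x)$ lies in the
union of the $\omega$-limit sets of the persistent critical points.
If these limit sets are minimal, then $\omega(x)$ equals one of them.
\end{enumerate}
\end{cor}

Blokh and Misiurewicz \cite{BM} identified typical limit sets with
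critical limit sets, for every conformal measure, when each recurrent
critical point lies in an invariant graph or has a minimal limit set
(and the non-recurrent ones satisfy a further condition). We treat
only area, but the limit sets of the reluctant points are
unrestricted.

Makienko \cite{Mk} proved that a map with totally disconnected Julia
set is structurally unstable if its postcritical set contains a
conical point. The next corollary asks more of the critical orbits
and nothing of the Julia set.

\begin{cor}\label{nopers}
Suppose that $f$ has no persistent critical point. Then either $J$
has zero area, or $J=\sphere$ and $f$ is ergodic. Unless $f$ is a
Latt\`es map, $J$ carries no invariant line field. If $f$ is
structurally stable, then it is hyperbolic.
\end{cor}

Finally, the Collet--Eckmann inequality is needed only along a
subsequence.

\begin{cor}\label{lyap}
Suppose that distinct recurrent critical points have distinct
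$\omega$-limit sets, and that each recurrent critical point $c$
satisfies
$$\limsup_{n\to\infty}\frac1n\log|(f^n)'(f(c))|>0.$$
Then $f$ has no persistent critical point. Thus $f$ has no Cremer
point or rotation domain, and Theorem~\ref{MT2}(2) and the
conclusions of Corollary~\ref{nopers} hold.
\end{cor}

\section{Pull-backs of a Disk}\label{secpull}

We use the basic theory of iteration freely, including the absence of
wandering domains and the classification of periodic Fatou components
\cite{Mi}. If $W$ is a pull-back of $V$ of depth $n$, its
\emph{chain} is the sequence $W_0=V,W_1,\dots,W_n=W$, where
$W_j=f^{n-j}(W)$ is a pull-back of depth $j$. If $V$ misses a forward
invariant set, then so do all of its pull-backs.

\subsection{Pull-backs of Bounded Degree}

The first lemma follows from compactness and the local normal form
$z\mapsto z^k$.

\begin{lem}\label{onestep}
There is $\e_0\in(0,1)$ with property (1) below, and for every
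$T\ge1$ there is $T'$ with property (2).
\begin{enumerate}
\item If $V$ is a simply connected domain and $\diam V<\e_0$, then
each component of $f^{-1}(V)$ is simply connected, has diameter less
than $1$, and contains at most one critical point.
\item Let $c$ be a critical point, let $z$ be sufficiently close to
$c$, and let $X\ni c$ be connected. If $f(X)$ lies within distance
$T\dist(f(z),f(c))$ of $f(c)$, then $X$ lies within distance
$T'\dist(z,c)$ of $c$.
\end{enumerate}
\end{lem}

The second is the usual bounded-degree form of Koebe's theorem
(compare \cite{CJY}, \cite{ST}).

\begin{lem}\label{koebe}
For $D\ge1$ and $\kappa>0$ there is
$\theta=\theta(D,\kappa)\in(0,\frac12)$ with the following property.
Let $W$ be a simply connected pull-back of $B(z,r)$, with $r\le1$,
$\diam W\le1$ and $\deg W\le D$. If $W'\subset W$ is a pull-back of
$B(z,\theta r)$ of the same depth, then
$\diam W'\le\kappa\dist(W',\partial W)$.
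\end{lem}

\begin{proof}
Identify $W$ and $B(z,r)$ conformally with $\bbd$, sending $z$ to
$0$. The iterate becomes a Blaschke product $g$ of degree at most
$D$. The set $\{|g|<t\}$ is covered by the disks of pseudo-hyperbolic
radius $t^{1/D}$ about the zeros of $g$. So the hyperbolic diameter
of $W'$ in $W$ tends uniformly to $0$ with $\theta$, and Koebe's
theorem gives the claim.
\end{proof}

The third is the Shrinking Lemma of Lyubich and Minsky \cite{LM}.
They state it for a fixed domain not contained in a rotation domain.
Uniformity in $z$ follows from the compactness of $J$.

\begin{lem}[\cite{LM}]\label{LM}
For $r\in(0,1]$ and $D\ge1$ there is a decreasing sequence
$\eta_n\to0$ with the following property. If $z\in J$ and $W$ is a
pull-back of $B(z,r)$ of depth $n$ with $\deg W\le D$, then each
pull-back of $B(z,r/2)$ of depth $n$ inside $W$ has diameter at most
$\eta_n$.
\end{lem}

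\begin{rem}\label{smallchain}
Every member of the chain of such a $W$ has degree at most $D$. Also,
pull-backs of bounded depth of a very small disk are uniformly small.
So, after decreasing $r$ in the definition of a conical point or set,
we may assume that the member of depth $j$ in the chain of each
relevant $U(x,n,r)$ has diameter at most $\eta_j$, and that all
members have diameter less than any prescribed positive constant. By
Lemma~\ref{onestep}(1), we may then assume that they are all simply
connected.
\end{rem}

\subsection{Exposed Critical Points}

Let $R$ be the set of recurrent critical points $c\notin\Pi$ such
that $f^i(c)$ is not critical for any $i\ge1$. We call the points of
$R$ \emph{exposed}. They are reluctant, because persistent points
belong to $\Pi$.

No critical point in $J$ is periodic. So the orbit of a recurrent
critical point $c\notin\Pi$ contains a last critical point $c'$. The
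point $c'$ is recurrent, and $c'\notin\Pi$ because
$c\in\omega(c)=\omega(c')$. Hence there is $i_0$ such that every
recurrent critical point $c\notin\Pi$ has an iterate $f^i(c)\in R$
with $0\le i\le i_0$.

Fix $\e_1\in(0,\e_0)$ smaller than each of the following numbers:
\begin{itemize}
\item $\dist(c,J)$, for critical points $c\notin J$;
\item $\inf_{k\ge1}\dist(c,f^k(c))$, for non-recurrent critical
points $c\in J$;
\item $\dist(c,f^k(c))$, for recurrent critical points $c$ and
$1\le k\le i_0$.
\end{itemize}
Let $D_0$ be the product of the local degrees of $f$ at all critical
points.

\begin{lem}\label{degree}
Let $W_0,\dots,W_n$ be a chain, with $W_0$ simply connected and
$\diam W_0\le1$. Suppose that
\begin{enumerate}
\item $\diam W_j<\e_1$ for $0\le j<n$;
\item no $W_j$ contains a critical point from $\Pi$ or from the Fatou
set;
\item $W_j\cap R=\emptyset$ for $1\le j<n$.
\end{enumerate}
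Then $W_n$ is simply connected, $\diam W_n\le1$, and $f^n:W_n\to W_0$
has degree at most $D_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{onestep}(1), it suffices to show that no critical point
$c$ lies in two sets $W_a,W_b$ with $1\le a<b\le n$. If it does, then
$W_a$ contains both $c$ and $f^{b-a}(c)$. By (1), (2) and the choice
of $\e_1$, the point $c$ is recurrent, $c\notin\Pi$, and $b-a>i_0$.
Take $i\le i_0$ with $f^i(c)\in R$. If $i=0$, then $W_a$ meets $R$.
If $i\ge1$, then $W_{b-i}$ meets $R$ and $a<b-i<n$. Both cases
contradict (3).
\end{proof}

\subsection{Stages}

If $c'\in\omega(c)$, then $\omega(c')\subset\omega(c)$. List the
reluctant classes so that a class comes before every class with a
strictly smaller limit set. Choose a large conical moment for each
class in turn, each moment larger than the preceding one. Together
with Remark~\ref{smallchain}, this allows us to assume the following.

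\begin{ass}\label{stass}
We have fixed $r\in(0,1)$, $D\ge1$, a decreasing sequence
$\eta_j\to0$, and an infinite sequence of \emph{stages}. A stage
assigns an integer $m_c$ to every $c\in R$, and $m_c\to\infty$ along
the sequence of stages. Writing $U_c(t)=U(c,m_c,t)$, at every stage
we have:
\begin{enumerate}
\item[(a)] $\deg U_c(r)\le D$, and the member of depth $j$ in the
chain of $U_c(r)$ is simply connected, with diameter at most
$\min\{1,\eta_j\}$;
\item[(b)] if $c,c'\in R$ and $c'\in\omega(c)$, then
$m_c\le m_{c'}$;
\item[(c)] if $c,c'\in R$ and $c'\notin\omega(c)$, then all members
of the chains of $U_c(r)$ and $U_{c'}(r)$ have diameter less than
$\frac12\dist(c',\omega(c))$.
\end{enumerate}
\end{ass}

In particular, $U_c(r)$ shrinks to $c$ along the sequence of stages.
The next lemma restricts the ways in which these domains can return
to one another.

\begin{lem}\label{returns}
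Given $\ell$, the following holds at all sufficiently late stages. If
$c,c'\in R$, $1\le i\le m_c$, and $f^i(U_c(r))$ meets $U_{c'}(r)$,
then $m_c\le m_{c'}$ and
$$\diam f^{m_c-i}(U_{c'}(r))\le\eta_\ell.$$
\end{lem}

\begin{proof}
The set $f^i(U_c(r))$ contains the point $f^i(c)\in\omega(c)$. So
$c'\in\omega(c)$ by (c), and $m_c\le m_{c'}$ by (b). Since $c$ is
exposed, $f^k(c)\ne c'$ for $1\le k\le\ell$. At a late stage $U_c(r)$
and $U_{c'}(r)$ are so small that this forces $i>\ell$. Now
$f^{m_c-i}(U_{c'}(r))$ is the member of the chain of $U_{c'}(r)$ of
depth $m_{c'}-m_c+i>\ell$, and (a) applies.
\end{proof}

\section{Restarting at a Critical Point}\label{secrestart}

In this section we prove Theorem~\ref{MT1}(1). We begin with the set
against which pull-backs will be measured.

\subsection{An Invariant Set Close to the Critical Values}

\begin{prop}\label{setF}
Let $y\in J\setminus\Pi$ and $\e,\kappa>0$. There is a closed forward
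invariant set $F$ such that
\begin{enumerate}
\item $F$ contains $\Pi$ and the critical points in the Fatou set,
and $F$ meets every disk of radius $\e$;
\item $F$ is disjoint from $R\cup\{y\}$;
\item for every $c\in R$ there is a point $z_c$ with $f(z_c)\in F$
and $$\dist(z_c,c)\le\kappa\dist(c,F).$$
\end{enumerate}
\end{prop}

\begin{proof}
Put $s=\theta(D,\kappa)r$ and $\sigma=s/(4D+2)$. Choose a finite set
$E$ that meets every disk of radius $\min\{\sigma,\e\}$ and consists
of Fatou points and of repelling periodic points outside the orbit of
$y$. Let $Q$ be the union of $\Pi$ with the closures of the orbits of
the points of $E$ and of the critical points in the Fatou set.

The orbit of a Fatou point can accumulate on $J$ only at a parabolic
cycle. So $Q\cap J$ consists of $\Pi$ and finitely many repelling
cycles, and $Q$ is disjoint from $R\cup\{y\}$. Take $\ell$ with
$\eta_\ell<\sigma$. Fix a stage so late that Lemma~\ref{returns}
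holds and every $U_c(r)$ misses $Q$.

Let $c\in R$ and $a_c=f^{m_c}(c)$. Since $U_c(r)$ is simply
connected, the map $f^{m_c}|_{U_c(r)}$ has fewer than $D$ critical
values. The disk $B(a_c,s)$ contains $D+1$ disjoint disks of radius
$2\sigma$, so one of them contains none of these values. Hence there
is $q_c\in E$ such that
\begin{equation}\label{free}
\begin{gathered}
B(q_c,\sigma)\subset B(a_c,s),\text{ and}\\
B(q_c,\sigma)\text{ contains no critical value of }
f^{m_c}|_{U_c(r)}.
\end{gathered}
\end{equation}
Choose $z_c\in U_c(s)$ with $f^{m_c}(z_c)=q_c$, and set
$$F=Q\cup\{f^i(z_c):c\in R,\ 1\le i<m_c\}.$$
This set is closed and forward invariant, it satisfies (1), and it
contains each $f(z_c)$. It does not contain $y$, because the orbit of
$y$ misses $E$.

We claim that $F$ misses $U_{c'}(r)$ for every $c'\in R$. Otherwise
$f^i(z_c)\in U_{c'}(r)$ for some $c\in R$ and $1\le i<m_c$. The set
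$X=f^{m_c-i}(U_{c'}(r))$ then contains $q_c$, and $\diam X<\sigma$ by
Lemma~\ref{returns}. So $X\subset B(q_c,\sigma)\subset B(a_c,r)$.
Thus $U_{c'}(r)$ is a connected subset of $f^{-(m_c-i)}(B(a_c,r))$.
It meets the component $f^i(U_c(r))$ of that set, and so it is
contained in this component. In particular, $c'=f^i(u)$ for some
$u\in U_c(r)$. As $i<m_c$, the point $u$ is critical for $f^{m_c}$,
and its image lies in $X$. This contradicts \eqref{free}.

The claim gives (2). Together with Lemma~\ref{koebe} it also gives
(3), since
$$\dist(z_c,c)\le\diam U_c(s)\le\kappa\dist(c,\partial U_c(r))
\le\kappa\dist(c,F).\qedhere$$
\end{proof}

\subsection{Pull-backs Stay Small}

\begin{thm}[Stability Theorem]\label{stability}
For every $y\in J\setminus\Pi$ and $\e>0$ there is a disk about $y$
all of whose pull-backs have diameter at most $\e$.
\end{thm}

\begin{proof}
We first fix the constants. Let $\theta=\theta(D_0,1)$. Let $K$ be
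such that every disk of radius $t\le1$ is covered by $K$ disks of
radius $\theta t/2$ centered in it, and put $L=KD_0$. We may assume
that $L\e<\e_1$. Let $T'$ correspond to $T=2^L$ in
Lemma~\ref{onestep}(2). Choose $\kappa>0$ so small that
$T'\kappa<\theta/2$ and that Lemma~\ref{onestep}(2) applies whenever
$\dist(z,c)\le\kappa$. Only now take $F$ and the points $z_c$ from
Proposition~\ref{setF}.

For $z\notin F$, put $\delta(z)=\dist(z,F)\le\e$ and
$$\wh B(z)=B(z,\delta(z)/2),\qquad b(z)=B(z,\theta\delta(z)/2).$$
Call a set $X$ \emph{small} if $\diam X\le\dist(X,F)$. Subsets of
small sets are small, and small sets have diameter at most $\e$. We
need one observation:
\begin{equation}\label{union}
\begin{gathered}
\text{if a connected set $Y$ is a union of at most $L$ small open
sets,}\\
\text{then $\diam Y\le L\e$, and $Y\subset B(u,2^L\delta(u))$ for
every $u\in Y$.}
\end{gathered}
\end{equation}
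Indeed, any point of $Y$ is reached from $u$ through at most $L$ of
the small sets, consecutive ones intersecting. The function $\delta$
at most doubles across a small set, so the $p$-th of these sets has
diameter at most $2^{p-1}\delta(u)$.

We prove by induction on $n$ that, \emph{for every $z\notin F$, every
pull-back of $b(z)$ of depth $n$ is small}. Taking $z=y$ then gives
the theorem. The case $n=0$ holds because $\theta<\frac12$.

Let $n\ge1$, and assume the statement for all depths less than $n$.
Let $W$ be a pull-back of $b(z)$ of depth $n$. Let
$\wh W_0,\dots,\wh W_n$ be the chain of the pull-back of $\wh B(z)$
of depth $n$ that contains $W$. All members of this chain miss $F$.
Let $k$ be the least $j\in\{1,\dots,n\}$ for which $\wh W_j$ meets
$R$, and let $k=n$ if there is no such $j$.

\emph{Step 1. If $j<n$ and $\deg\wh W_j\le D_0$, then $\wh W_j$ is a
union of at most $L$ small open sets.} On $\wh B(z)$ we have
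$\delta\ge\delta(z)/2$. So $\wh B(z)$ is covered by $K$ disks $b(w)$
with $w\in\wh B(z)$. Each set $b(w)\cap\wh B(z)$ is convex, hence
connected, so its preimage under the proper map
$f^j:\wh W_j\to\wh B(z)$ has at most $D_0$ components. Each of these
components lies in a pull-back of $b(w)$ of depth $j$, and is small
by the induction hypothesis.

\emph{Step 2. For $j\le k$, the domain $\wh W_j$ is simply connected,
$\diam\wh W_j\le1$, and $\deg\wh W_j\le D_0$.} This is clear for
$j=0$. Suppose that $1\le j\le k$ and that it holds for
$0,\dots,j-1$. By Step~1 and \eqref{union}, the domains
$\wh W_0,\dots,\wh W_{j-1}$ have diameter at most $L\e<\e_1$. The
chain misses $F$, and $\wh W_1,\dots,\wh W_{j-1}$ miss $R$. So
Lemma~\ref{degree} gives the assertion for $j$.

\emph{Step 3. The restart.} If $k=n$, then Step~2 and
Lemma~\ref{koebe} give
$$\diam W\le\dist(W,\partial\wh W_n)\le\dist(W,F),$$
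so $W$ is small.

If $k<n$, then $\wh W_k$ contains a point $c\in R$, and
$f(c)\in\wh W_{k-1}$. Since $f(z_c)\in F$, we have
$\delta(f(c))\le\dist(f(z_c),f(c))$. By Steps~1 and~2 and
\eqref{union}, the set $\wh W_{k-1}=f(\wh W_k)$ therefore lies within
distance $2^L\dist(f(z_c),f(c))$ of $f(c)$. By
Lemma~\ref{onestep}(2), the set $\wh W_k$ lies within distance
$$T'\dist(z_c,c)\le T'\kappa\,\delta(c)<\theta\delta(c)/2$$
of $c$. That is, $\wh W_k\subset b(c)$. Hence $W$ is contained in a
pull-back of $b(c)$ of depth $n-k<n$, and $W$ is small by the
induction hypothesis.
\end{proof}

The Stability Theorem applies in particular at the points of $R$.
Since $U_c(r)$ shrinks to $c$, we obtain the following.

\begin{cor}\label{stagesmall}
Given $\e>0$, at all sufficiently late stages every pull-back of
every $U_c(r)$ misses $\Pi$ and has diameter less than $\e$.
\end{cor}

\subsection{Pull-backs Shrink}

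From now on, all the chains we consider meet $J$, miss $\Pi$, and
consist of domains of diameter less than $\e_1$. For such chains,
conditions (1) and (2) of Lemma~\ref{degree} hold automatically.

\begin{thm}\label{shrinking}
Every $y\in J\setminus\Pi$ is the center of a disk whose pull-backs
have diameters tending uniformly to zero with the depth.
\end{thm}

\begin{proof}
By the Stability Theorem, there is a disk $B(y,\rho)$ that misses
$\Pi$ and all of whose pull-backs have diameter less than
$\min\{\e_1,r\}$. These pull-backs are simply connected by
Lemma~\ref{onestep}(1). We show that $B(y,\rho/2)$ is as required.

Given $\e>0$, fix a stage as in Corollary~\ref{stagesmall}, and let
$m$ be an integer with $m\ge m_c$ for all $c\in R$. Consider a chain
$W_0=B(y,\rho),\dots,W_n$ with $n\ge m$.

Suppose that some $W_j$ with $j\ge m$ contains a point $c\in R$. Then
$f^{m_c}(W_j)=W_{j-m_c}$ contains $f^{m_c}(c)$ and has diameter less
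than $r$. So $W_j\subset U_c(r)$, and $\diam W_n<\e$.

Otherwise Lemma~\ref{degree} applies to $W_m,\dots,W_n$, and
$\deg W_n\le d^mD_0$. This bound does not depend on the chain. By
Lemma~\ref{LM}, once $n$ is large enough, the pull-backs of
$B(y,\rho/2)$ of depth $n$ inside $W_n$ have diameter less than $\e$.
\end{proof}

\section{Orbits That Accumulate Outside $\Pi$}\label{secconical}

We now recover bounds on the degree along individual orbits. The
following lemma is a form of Rivera-Letelier's backward contraction
\cite{RL}, valid at the scales given by the stages.

\begin{lem}\label{contraction}
At all sufficiently late stages the following holds. If $c,c'\in R$
and $W$ is a pull-back of $U_{c'}(r)$ of depth $i\ge1$ that contains
$c$, then $W\subset U_c(r/2)$.
\end{lem}

\begin{proof}
Since $W$ is connected and contains $c$, it suffices to show that
$\diam f^{m_c}(W)<r/2$. If $i\ge m_c$, then $f^{m_c}(W)$ is a
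pull-back of $U_{c'}(r)$, and we use Corollary~\ref{stagesmall}. If
$i<m_c$, then $f^i(c)\in U_{c'}(r)$ and
$f^{m_c}(W)=f^{m_c-i}(U_{c'}(r))$. In this case we use
Lemma~\ref{returns}, with $\ell$ chosen so that $\eta_\ell<r/2$.
\end{proof}

\begin{thm}\label{conical}
If $x\in J$ and $\omega(x)\not\subset\Pi$, then $x$ is conical.
\end{thm}

\begin{proof}
First suppose that $\omega(x)$ meets $R$. Fix a stage at which
Lemma~\ref{contraction} holds, and at which
Corollary~\ref{stagesmall} holds with $\e=\e_1$. Let $n\ge0$ be the
first moment at which the orbit of $x$ lies in
$\bigcup_{c\in R}U_c(r/2)$, say $f^n(x)\in U_{c'}(r/2)$. Let
$W_0=U_{c'}(r),\dots,W_n$ be the chain with $x\in W_n$.

If some $W_i$ with $i\ge1$ contained a point $c\in R$, then
Lemma~\ref{contraction} would give $f^{n-i}(x)\in U_c(r/2)$, contrary
to the choice of $n$. So $f^n:W_n\to U_{c'}(r)$ has degree at most
$D_0$, by Lemma~\ref{degree}. Put $N=n+m_{c'}$. Since
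$B(f^N(x),r/2)\subset B(f^{m_{c'}}(c'),r)$, we conclude that
$$\deg U(x,N,r/2)\le D_0D.$$
Late stages give arbitrarily large $N$, so $x$ is conical.

Now suppose that $\omega(x)$ misses $R$. A preimage of a conical
point is conical. So we may replace $x$ by an iterate and assume that
its orbit stays at distance greater than some $\e\in(0,\e_1)$ from
$R$. Take $y\in\omega(x)\setminus\Pi$. By the Stability Theorem,
there is a disk $B(y,\rho)$ that misses $\Pi$ and whose pull-backs
have diameter at most $\e$. For infinitely many $n$ we have
$f^n(x)\in B(y,\rho/2)$. For each such $n$, the chain of pull-backs
of $B(y,\rho)$ along the orbit of $x$ misses $R$. By
Lemma~\ref{degree}, $\deg U(x,n,\rho/2)\le D_0$.
\end{proof}

This completes the proof of Theorem~\ref{MT1}.

\begin{proof}[Proof of Theorem~\ref{MT2}]
By Theorem~\ref{conical}, the limit set of a non-conical point lies
in $\Pi$. Conversely, each class is now a single point, so a
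persistent critical point is itself non-conical. A parabolic periodic
point $p$ is also non-conical. Indeed, for fixed $r$ all the domains
$U(p,n,r)$ contain one small attracting petal, which is incompatible
with Remark~\ref{smallchain}. This proves the first assertion.

If (1) holds, then $\Pi$ consists of the parabolic cycles. By the
Leau--Fatou flower theorem, a point of $J$ whose orbit converges to a
parabolic cycle lands on it. So (2) holds. Finally, (2) implies (1),
because a recurrent critical point is not preperiodic.
\end{proof}

\section{Neutral Dynamics, Area and Lyapunov
Exponents}\label{secapp}

\begin{proof}[Proof of Corollary~\ref{neutral}]
Let $p\in J\setminus\Pi$ have period $k$. Take a small disk about
$p$, and let $W_n$ be its pull-back of depth $kn$ containing $p$. By
Theorem~\ref{MT1}(1) and Lemma~\ref{onestep}(1), the domains $W_n$
are simply connected and shrink to $p$. For large $n$ the map
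$f^k:W_{n+1}\to W_n$ is therefore conformal, and
$\overline{W_{n'}}\subset W_n$ for some $n'>n$. By the Schwarz lemma,
$p$ is repelling. So every Cremer point lies in $\Pi$, and hence in
the limit set of a persistent point.

Let $y$ lie on the boundary of a rotation domain $\Delta$. Every disk
about $y$ contains a closed disk inside $\Delta$. The preimages of
this closed disk within the cycle of $\Delta$ have diameters bounded
below. So $y\in\Pi$ by Theorem~\ref{shrinking}. There are finitely
many parabolic periodic points, and $\partial\Delta$ has no isolated
points. Hence $\partial\Delta$ lies in the union of the limit sets of
the persistent points, which is closed.
\end{proof}

The next lemma is the standard density argument (compare \cite{L1},
\cite{H}).

\begin{lem}\label{density}
If $X$ is measurable, $f(X)\subset X$, and some density point $x$ of
$X$ is conical, then $X$ has full area in $\sphere$.
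\end{lem}

\begin{proof}
By Remark~\ref{smallchain}, there are simply connected domains
$U(x,n_k,\rho)$ of bounded degree that shrink to $x$. Let
$\varphi_k:\bbd\to U(x,n_k,\rho)$ be Riemann maps with
$\varphi_k(0)=x$, and put $g_k=f^{n_k}\circ\varphi_k$. When the
target disk is identified with $\bbd$, the map $g_k$ becomes a
Blaschke product of bounded degree that vanishes at $0$. So along a
subsequence, $g_k$ converges locally uniformly to a non-constant map
$g$ with $g(0)\in J$.

Let $\bbd'=\{|z|<\frac12\}$. For large $k$, the set $g_k(\bbd')$
contains a fixed disk $V$ about $g(0)$, and the maps $g_k$ are
uniformly Lipschitz on $\bbd'$. By Koebe's theorem, the area of
$\bbd'\setminus\varphi_k^{-1}(X)$ tends to zero. The image of this
set under $g_k$ contains $V\setminus X$, so $V\setminus X$ has zero
area. The iterates of $V$ cover all but at most two points of
$\sphere$, and the lemma follows.
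\end{proof}

\begin{proof}[Proof of Corollary~\ref{typical}]
The set of conical points is forward invariant. If it has positive
area, then it has full area by Lemma~\ref{density}, and so
$J=\sphere$. By the same lemma, every forward invariant set of
positive area then has full area. Hence $f$ is ergodic, and the
points whose orbits avoid a given disk form a null set. This is (1).

Otherwise $\omega(x)\subset\Pi$ for almost every $x\in J$, by
Theorem~\ref{conical}. An $\omega$-limit set is never the disjoint
union of two non-empty closed forward invariant sets. So if
$\omega(x)\subset\Pi$ contains a parabolic cycle outside the limit
sets of the persistent points, then $\omega(x)$ equals that cycle.
This happens for only countably many $x\in J$. If the limit sets of
the persistent points are minimal, then any two are equal or
disjoint, and the same property shows that $\omega(x)$ is one of
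them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nopers}]
The first assertion follows from Corollary~\ref{typical}. By
Theorem~\ref{conical}, all but countably many points of $J$ are
conical. A rational map with an invariant line field on a set of
conical points of positive area is a Latt\`es map (\cite{H}; see also
\cite{MM}), which gives the second assertion. Finally, a structurally
stable map is hyperbolic or has an invariant line field on its Julia
set \cite{MSS}. Latt\`es maps have preperiodic critical points and
are not structurally stable.
\end{proof}

Corollary~\ref{lyap} follows by applying the next lemma to each
$f(c)$. The lemma is essentially known: the proof combines Pliss's
lemma with the shadows of Przytycki and Rohde \cite{PR} (compare
\cite{LPS}). We include it for completeness.

\begin{lem}
If $x\in J$ and $\limsup\frac1n\log|(f^n)'(x)|>0$, then $x$ is
conical.
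\end{lem}

\begin{proof}
Put $x_k=f^k(x)$, $M=\max|f'|>1$ and
$\phi_k=\log(M/|f'(x_k)|)\ge0$. Choose $\lambda>0$ such that
$|(f^N)'(x)|\ge e^{2\lambda N}$ for infinitely many $N$. For these
$N$ we have $\sum_{k<N}\phi_k\le N\log M$. By Pliss's lemma \cite{P},
there is $\alpha>0$, independent of $N$, such that at least
$\alpha N$ of the moments $n\le N$ satisfy
\begin{equation}\label{pliss}
|(f^{n-k})'(x_k)|\ge e^{\lambda(n-k)}\qquad(0\le k<n).
\end{equation}
Say that $k$ \emph{shadows} $n$ if $k<n\le k+4\phi_k/\lambda$. The
number of such pairs with $n\le N$ is at most $4N\lambda^{-1}\log M$.
So there is $S$, independent of $N$, such that at most $\alpha N/2$
moments $n\le N$ have more than $S$ shadows. Hence there are
arbitrarily large $n$ that satisfy \eqref{pliss} and have at most $S$
shadows. Fix one of them.

By the local normal form and the inverse function theorem, there are
$A\ge1$ and $a>0$ with the following properties for non-critical $z$.
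If $s<a$, then $U(z,1,s)\subset B(z,As/|f'(z)|)$. If
$s<a|f'(z)|^2$, then $f$ is injective on $U(z,1,s)$, and
$U(z,1,s)\subset B(z,e^{\lambda/2}s/|f'(z)|)$.

Define $s_n=\rho$ and $s_k=A_ks_{k+1}/|f'(x_k)|$ for $k<n$, where
$A_k=A$ if $k$ shadows $n$, and $A_k=e^{\lambda/2}$ otherwise. By
\eqref{pliss},
$$s_k\le A^S\rho\,e^{-\lambda(n-k)/2}.$$
If $k$ does not shadow $n$, then $|f'(x_k)|^2\ge
e^{-\lambda(n-k)/2}$. Choose $\rho$ with $A^Se^{\lambda/2}\rho<a$.
Then every $s_k$ is less than $a$, and $s_{k+1}<a|f'(x_k)|^2$
whenever $k$ does not shadow $n$. By downward induction on $k$, we
get $f^k(U(x,n,\rho))\subset B(x_k,s_k)$, and $f$ is injective on
$f^k(U(x,n,\rho))$ unless $k$ shadows $n$. Therefore
$\deg U(x,n,\rho)\le d^S$. Since $\rho$ and $S$ do not depend on $n$,
the point $x$ is conical.
\end{proof}

\end{document}
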